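\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Cen}{\mathrm C}
\newcommand{\ZZ}{\mathrm Z}
\newcommand{\I}{\mathrm I}
\newcommand{\Sp}{\mathrm S}
\newcommand{\jj}{\mathfrak j}
\newcommand{\ov}{\overline}
\newcommand{\GEN}[1]{\langle #1\rangle}

\title[Common gradings of modular group algebras]{Common gradings of group algebras and the Modular Isomorphism Problem in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

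\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We prove that a finite $p$-group is determined by its group algebra over $\F_p$ whenever it has an elementary abelian normal subgroup whose centralizer has class at most $2$. This solves the Modular Isomorphism Problem for all groups whose commutator subgroup has exponent $p$, and leads to its solution for all groups of order at most $p^7$. More generally, every abelian normal subgroup of an arbitrary finite $p$-group gives rise to an explicit quotient that is recovered from the group algebra over any field of characteristic $p$. In particular, groups with an abelian maximal subgroup are determined, which is false for $p=2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite $p$-group and let $k$ be a field of characteristic $p$. The algebra $kG$ contains many groups of units that form a basis, and it has been asked since the 1950s whether they are all isomorphic.
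\begin{quote}
\textbf{Modular Isomorphism Problem}: If $kG\cong kH$ as $k$-algebras, does it follow that $G\cong H$?
\end{quote}
For $p=2$ the answer is negative \cite{GMR}. For odd $p$ the problem is open. Garc\'ia-Lucas, del R\'io and Stanojkovski \cite{GRS} showed that the two cases really differ: if $G'$ is cyclic and $p$ is odd, then $kG$ determines invariants of $\Cen_G(G')$ that it fails to determine for $p=2$.

Most of the known positive answers concern groups that are small or close to abelian; see the survey \cite{Mar}. Over $\F_p$, with $p$ odd, they include groups of order at most $p^5$ \cite{SS}, metacyclic groups \cite{San96}, groups with center of index $p^2$ \cite{Dre}, elementary abelian-by-cyclic groups \cite{Bag} and some groups of maximal class \cite{BC,BK}. Groups of class $2$ are covered if they are $2$-generated \cite{BdR} or have cyclic center \cite{GM}. When $G'$ has exponent $p$, the problem was solved in class $2$ by Sandling \cite{San89} and for certain groups of class $3$ in \cite{MM,MS}. Recently Tuzzolo \cite{Tuz} solved it for groups of exponent $p$ and class less than $p$, and for groups of class at most $p-2$ with $\exp(G)\le p^2$ and $\exp(G')=p$.

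The results of this paper put no bound on the class, the derived length, the exponent or the number of generators.

\begin{maintheorem}\label{A}
Let $p$ be an odd prime and let $G$ be a finite $p$-group. Assume that $\Cen_G(E)$ has class at most $2$ for some elementary abelian normal subgroup $E$ of $G$. If $\F_pG\cong\F_pH$ then $G\cong H$.
\end{maintheorem}

\begin{maincorollary}\label{B}
For $p$ odd, the Modular Isomorphism Problem over $\F_p$ has a positive answer for
\begin{enumerate}[label=$(\arabic*)$]
\item all $p$-groups whose commutator subgroup has exponent $p$;
\item all $3$-groups of maximal class;
\item all groups of order dividing $p^7$.
\end{enumerate}
\end{maincorollary}

Theorem~\ref{A} is part of a statement about arbitrary $p$-groups. For an abelian normal subgroup $A$ of $G$ put
$$R(A)=\GEN{\,g\in\Cen_G(\Omega_1(A)) : [A,g]\text{ is cyclic}\,}.$$
This is a normal subgroup of $G$ containing $\Cen_G(A)$, and it equals $\Cen_G(A)$ if $A$ is elementary abelian.

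\begin{maintheorem}\label{C}
Let $k$ be a field of odd characteristic $p$ and let $G$ and $H$ be finite $p$-groups with $kG\cong kH$. Let $A$ be an abelian normal subgroup of $G$ and put $R=R(A)$.
\begin{enumerate}[label=$(\arabic*)$]
\item There is a normal subgroup $S$ of $H$ such that $G/R'\cong H/S'$ and $k'R\cong k'S$ for some finite field $k'$ of characteristic $p$. In particular, $G\cong H$ if $R$ is abelian.
\item If $R$ has class at most $2$ and $k$ is an extension of $\F_p$ of odd degree, then $G\cong H$.
\end{enumerate}
\end{maintheorem}

\begin{maincorollary}\label{D}
Over every field of odd characteristic $p$, the Modular Isomorphism Problem has a positive answer for $p$-groups with an abelian maximal subgroup, and for the Sylow $p$-subgroups of the finite symmetric and general linear groups.
\end{maincorollary}

The $2$-groups of \cite{GMR} have an abelian maximal subgroup, so the hypothesis on $p$ cannot be dropped. We do not settle the problem for all groups of odd order. What remains are the groups in which every $R(A)$ has class at least $3$; some of the groups studied in \cite{GRS} are of this kind. By a theorem of Alperin, each remaining group has a normal subgroup $N$ of class at least $3$ with $\Omega_1(N)\le \ZZ(N)$.

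The proof has two parts. The first shows that, up to conjugation and a small error, every group basis of $kG$ is homogeneous for the grading by $G/R$. The grading is refined one step at a time by conjugating diagonalizable derivations. This is close in spirit to Winter's switching of tori \cite{Win}; see \cite{BR} for tori of derivations of associative algebras. The second part recovers $G$ from the graded algebra when $R$ has class at most $2$. An isomorphism defines a bimodule, and suitable tensor powers of it are cyclic over an \emph{abelian} normal subgroup. Logarithmic derivatives then produce group homomorphisms, which are turned into an isomorphism by hermitian methods in the style of \cite{QSS}.

Section~\ref{Prel} fixes the notation and collects the tools. The two parts occupy Sections~\ref{Grad} and~\ref{Two}, and the main results are deduced in Section~\ref{Proofs}.

\section{Notation and preliminaries}\label{Prel}

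From now on $p$ is an odd prime and, unless otherwise stated, $k$ is a finite field of characteristic $p$. We write $\OO$ for its ring of Witt vectors and $F$ for its Frobenius automorphism. Our conventions are ${}^xy=xyx^{-1}$ and $[x,y]=xyx^{-1}y^{-1}$. The augmentation ideal of $kG$ is $\I(G)$, and a \emph{group basis} of $kG$ is a subgroup of $1+\I(G)$ that is a $k$-basis. For $Y\subseteq G$, let $\pi_Y$ be the projection of a group ring of $G$ onto the span of $Y$.

\begin{proposition}\label{Known}
Let $G$ and $H$ be finite $p$-groups.
\begin{enumerate}[label=$(\arabic*)$]
\item \cite{GR24} If $G$ and $H$ have isomorphic group algebras over some field of characteristic $p$, then they do over some finite field of characteristic $p$.
\item \cite[Section~6]{San85} The ideal $\I(G')kG$ is generated by the elements $xy-yx$. The span $\mathcal N$ of the non-central class sums equals $\ZZ(kG)\cap[kG,kG]$ and is an ideal of $\ZZ(kG)=k\ZZ(G)\oplus\mathcal N$. The orders of $G'$ and $G'\cap\ZZ(G)$ are determined by $kG$, and hence so is the property of having class at most $2$.
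\item \cite[Theorem~7.3]{Oli} If $G$ is abelian, every unit of finite order of $\OO G$ lies in $\OO^\times G$.
\end{enumerate}
\end{proposition}

For a finite abelian $p$-group $X$ put
$$\jj(X)=\I(\Omega_1(X))kX=\{y\in kX:y^p=0\},\qquad V(X)=(1+\I(X))/(1+\jj(X)^2).$$
The \emph{linear part} is the homomorphism $\ell:V(X)\to k\otimes X$ given by $\sum v_xx\mapsto\sum v_x\otimes x$. Let $d:\OO X\to\OO X\otimes X$ be the $\OO$-linear derivation with $dx=x\otimes x$ for $x\in X$. The formula
$$u^{-1}du=\sum_{x\in X}x\,\rho_x(u)$$
defines homomorphisms $\rho_x:(\OO X)^\times\to\OO\otimes X$.

\begin{lemma}\label{Rho}
\begin{enumerate}[label=$(\arabic*)$]
\item Let $u\in\OO X$ have augmentation $1$ and trivial image in $V(X)$. Then $\log u=\sum\lambda_xx$ with $\lambda_x\in\OO$, and $\rho_x(u)=\lambda_x\otimes x$ for all $x\in X$.
\item The map $\rho_1$ induces an $\operatorname{Aut}(X)$-equivariant homomorphism $\rho:V(X)\to\OO\otimes X$ with $\rho(x)=1\otimes x$ for $x\in X$.
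\item If $\exp(X)\le p^n$ then $p^{n-1}\rho(v)=p^{n-1}F^n(\ell(v))$ for all $v\in V(X)$. On the right, $p^{n-1}$ is regarded as a map $k\otimes X\to\OO\otimes X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The claim is that $\log u$ is integral and $u^{-1}du=d\log u$. The units in question are products of elements $1+py$ and $1+yt$, where $y\in\OO X$ and $t=(e-1)(e'-1)$ with $e,e'\in\Omega=\Omega_1(X)$. For $1+py$ the logarithmic series can be differentiated term by term. To do the same for $1+yt$ we need $t^n/n\in\Z_p\Omega$ and $d(t^n/n)=t^{n-1}dt$. This is clear if $p\nmid n$. If $p\mid n$, then $(e-1)^p,(e'-1)^p\in p\Z_p\Omega$ gives $t^n/n\in p\Z_p\Omega$. As $p\,d(\Z_p\Omega)=0$, both $d(t^n/n)$ and $t^{p-1}dt=t^{p-1}((e'-1)de+(e-1)de')$ vanish.

(2) This follows from (1), since $\lambda_1\otimes1=0$.

(3) In $V(X)$ we have $v^{p^{n-1}}=\prod_x\bigl(1+v_x^{p^{n-1}}(x^{p^{n-1}}-1)\bigr)$. If $e$ has order $p$ and $s\in k$, then $(1+s(e-1))^{-1}=(1-s+se)^{p-1}$, whence $\rho(1+s(e-1))=s^p\otimes e$.
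\end{proof}

In a ring with involution, a \emph{projection} is an element $e=e^*=e^2$ and a \emph{partial isometry} is an element $g$ with $gg^*g=g$. We write $e\sim e'$ if $e=g^*g$ and $e'=gg^*$ for a partial isometry $g$.

\begin{lemma}\label{Witt}
Let $\mathcal R$ be a finite $\Z_p$-algebra with involution and let $e_0,e,e'$ be pairwise orthogonal projections.
\begin{enumerate}[label=$(\arabic*)$]
\item If $e_0+e\sim e_0+e'$ then $e\sim e'$.
\item Assume that $[k:\F_p]$ is odd, or that $\mathcal R$ is a product of two rings exchanged by the involution. If $e'(\OO\otimes\mathcal R)e$ contains a non-zero partial isometry, then so does $e'\mathcal Re$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $e\mathcal R$ carries the non-singular hermitian form $x^*y$. A partial isometry in $e'\mathcal Re$ is an isometry between orthogonal summands of $e\mathcal R$ and $e'\mathcal R$. As $2$ is invertible, orthogonal decompositions and isometries lift modulo the radical, and Morita equivalence reduces us to four cases (see \cite{QSS} or \cite[Chapter~II]{Knus}). These are vector spaces over a finite field with no form (for two factors exchanged by the involution), or with a non-singular unitary, alternating or symmetric form. Now (1) is Witt's cancellation theorem.

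In (2), both spaces are non-zero in some component. Two non-zero spaces of the same type have a common non-zero orthogonal summand, unless both are symmetric of dimension $1$ and their ratio is a non-square. A non-square remains a non-square in an extension of odd degree.
\end{proof}

Finally, for every $m\ge1$ there is a polynomial $P\in\Z_p[T]$ such that
\begin{equation}\label{P}
P(1)=1\quad\text{and}\quad TP^3\equiv P \bmod (T^{2m}-T^m).
\end{equation}
Indeed, $\Z_p[T]/(T^{2m}-T^m)$ is a product of complete local rings. Take for $P$ the binomial series $T^{-1/2}$ in the factor where $T-1$ is not a unit, and $0$ in the other factors.

\section{Gradings common to two group bases}\label{Grad}

\emph{In this section $G$ is a finite $p$-group, $A$ is an abelian normal subgroup of $G$, and}
$$E=\Omega_1(A),\qquad R=R(A),\qquad J=\I(E)kG.$$
The ideals $J$ and $J^2$ are stable under $\pi_Y$ whenever $Y$ is a union of cosets of $E$.

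Let $N$ be a normal subgroup of $G$ containing $R$. A group basis $H$ of $kG$ is \emph{adapted to $N$} if there are an epimorphism $\sigma:H\to G/N$, with kernel $M$ say, and an algebra isomorphism $\varphi:kM\to kN$ such that, writing $h_0=\pi_{\sigma(h)}(h)$,
\begin{equation}\label{Adapted}
h\equiv h_0\bmod J\quad(h\in H),\qquad\varphi(m)\equiv m_0\bmod J^2\quad(m\in M).
\end{equation}
In that case $h-h_0$ lies in $J$ and has no component in the coset $\sigma(h)$. Therefore
\begin{equation}\label{Mult}
(hh')_0\equiv h_0h'_0\bmod J^2\qquad(h,h'\in H).
\end{equation}

\begin{theorem}\label{Grading}
After an extension of $k$ of odd degree, any given group basis of $kG$ is conjugate by a unit to one that is adapted to $R$.
\end{theorem}

Every group basis is adapted to $G$, and we will descend from $G$ to $R$ in steps of index $p$.

\begin{lemma}\label{Step}
Let $R<N\trianglelefteq G$. There are normal subgroups $B$ and $N_1$ of $G$, with $E\le B\le A$ and $R\le N_1<N$ and $[N:N_1]=p$, having the following property. For every $g\in N\setminus N_1$ and every homomorphism $\eta:\Cen_B(g)\to\F_p$ there is $b\in B$ such that
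$$1\ne[b,g]\in E\cap\ZZ(N)\quad\text{and}\quad\eta(b^p)=0.$$
\end{lemma}

\begin{proof}
Suppose that $N$ does not centralize $E$. Choose $b\in E\setminus\Cen_E(N)$ fixed by $G$ modulo $\Cen_E(N)$. Then $\Cen_N(b)$ is normal in $G$ and $R\le\Cen_N(b)<N$. Take $B=E$ and any $N_1$ as in the statement that contains $\Cen_N(b)$. The same $b$ works for all $g$ and $\eta$.

If $N$ centralizes $E$, take $B=A$ and any $N_1$. As $g\notin R$, the group $[A,g]\cong A/\Cen_A(g)$ is not cyclic. Hence the homomorphism $\Omega_1(A/\Cen_A(g))\to\F_p$ induced by $b\mapsto\eta(b^p)$ has non-trivial kernel, and this provides $b$.
\end{proof}

Fix $N$, $N_1$ and $B$ as in Lemma~\ref{Step}, and a homomorphism $\chi:N\to\F_p$ with kernel $N_1$. Let $\partial$ be the derivation of $\F_pN$, or of any scalar extension, with $\partial(x)=\chi(x)x$ for $x\in N$. Call a derivation $D$ of $\F_pN$ \emph{small} if $\partial D-D\partial=\lambda D$ for some $\lambda\in\F_p^\times$ and, for some non-trivial $z\in E\cap\ZZ(N)\cap N'$,
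$$D(N)\subseteq(z-1)^{p-2}\F_pN\quad\text{and}\quad D(B)\subseteq(z-1)^{p-1}\F_pN.$$
The exponent $p-2$ is positive only for odd $p$. This is where the argument breaks down in characteristic $2$.

\begin{lemma}\label{Small}
On the derivations of $\F_pN$, the image of $\operatorname{ad}\partial$ is spanned by inner derivations and small derivations.
\end{lemma}

\begin{proof}
The formula $D(x)=c(x)x$ identifies derivations with $1$-cocycles $c:N\to\F_pN$ for the conjugation action. If $c$ takes values in the span $Y$ of the conjugacy class of $g$, then $\operatorname{ad}\partial(D)=\chi(g)D$. So it suffices to show that, for $g\notin N_1$, such a cocycle is cohomologous to one that defines a small derivation.

Let $O$ be the $B$-orbit of $g$. By Shapiro's lemma $H^1(B,\F_pO)\cong\operatorname{Hom}(\Cen_B(g),\F_p)$. Let $\eta$ correspond to the $O$-component of $c|_B$, take $b$ as in Lemma~\ref{Step} and put $z=[b,g]$. Then $b$ acts on $O$ as multiplication by $z$. Thus $(z-1)^{p-1}\F_pO$ is the permutation module on $B/B_1$, where $B_1=\Cen_B(g)\GEN b$. Its inclusion in $\F_pO$ induces on $H^1$ the restriction of homomorphisms from $B_1$ to $\Cen_B(g)$. Since $\eta(b^p)=0$, the map $\eta$ extends to $B_1$. Hence the $O$-component of the class of $c|_B$ comes from the $N$-submodule $Y_1=(z-1)^{p-1}Y$. That class is $N$-invariant, and $N$ permutes the $B$-orbits in the conjugacy class transitively, so the same holds for all components. After subtracting a coboundary we therefore have $c(B)\subseteq Y_1$.

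Since $B$ is normal, it follows that every $c(x)$ is fixed by $B$ modulo $Y_1$. On each $B$-orbit, multiplication by $z$ is the action of a conjugate of $b$. Thus $(z-1)c(x)\in Y_1$. As $Y$ is free over $\F_p\GEN z$, we get $c(x)\in(z-1)^{p-2}Y$.
\end{proof}

\begin{lemma}\label{Conj}
Let $M$ be a group basis of $kN$. After an extension of $k$ of odd degree, there are a homomorphism $\psi:M\to\F_p$, a unit $u\in1+\I(N)$ and an automorphism $\gamma$ of $kN$ such that
$$\partial(\gamma({}^um))=\psi(m)\,\gamma({}^um)\qquad(m\in M).$$
Moreover $\gamma$ preserves $J\cap kN$ and $J^2\cap kN$, and
\begin{equation}\label{Gamma}
\gamma(x)\equiv x\bmod J,\qquad\gamma(b)\equiv b\bmod J^2,\qquad\pi_{N_1}(\gamma^{-1}(y))\equiv y\bmod J^2
\end{equation}
for all $x\in kN$, $b\in B$ and $y\in kN_1$.
\end{lemma}

\begin{proof}
We first work over an algebraic closure $\ov k$. Let $\mathfrak d$ be the Lie algebra of derivations of $\ov kN$, and let $\mathfrak n$ be the ideal of those that induce $0$ on the largest commutative quotient $\Lambda$ of $\ov kN$. The elements of $\mathfrak n$ map $\I(N)$ into $\I(N)^2$, so they are nilpotent. By Lemma~\ref{Small}, $\operatorname{ad}\partial(\mathfrak d)\subseteq\mathfrak n$.

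Write $M/M'=\prod\GEN{m_i}$. The homomorphisms $M\to\F_p$ dual to the $m_i$ define derivations $\partial_i$ of $\ov kM=\ov kN$, in the same way as $\chi$ defines $\partial$. On $\Lambda=\ov k[M/M']$ we have $\partial=\sum f_i\partial_i$ with $f_i\in\Lambda$. There $\partial$ commutes with every $\partial_j$, so $\partial_j(f_i)=0$. Now $\partial^p=\partial$ gives $f_i^p=f_i$, that is, $f_i\in\F_p$. Hence there is a homomorphism $\psi:M\to\F_p$ such that the derivation $\partial':m\mapsto\psi(m)m$ belongs to the variety
$$\mathcal T=\{D\in\partial+\mathfrak n:D^p=D\}.$$
For large $n$ the map $D\mapsto D^{p^n}$ sends the affine space $\partial+\mathfrak n$ onto $\mathcal T$, so $\mathcal T$ is irreducible. A tangent vector $D$ at $\partial$ satisfies $(\operatorname{ad}\partial)^{p-1}(D)=D$. Therefore $\dim\mathcal T\le\dim\operatorname{ad}\partial(\mathfrak d)$.

Let $D$ be small. As $p\ge3$ and $z\in B$, it maps $(z-1)^i\ov kN$ into $(z-1)^{i+1}\ov kN$. Thus $D^i(x)D^j(y)=0$ whenever $i+j\ge p$, and the maps $\exp(tD)=\sum_{i<p}t^iD^i/i!$ form a one-parameter group of automorphisms. These groups generate a connected algebraic group $U_1$ defined over $\F_p$ \cite[2.2]{Bor}. A product of elements $\exp(t_iD_i)$ is congruent to $1+\sum t_iD_i$ modulo $J^2$. It follows that all $\gamma\in U_1$ have the properties in the last sentence of the lemma.

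Let $U=(1+\I(N))\rtimes U_1$, the first factor acting on $\ov kN$ by conjugation. This connected unipotent group acts trivially on $\Lambda$, and so it acts on $\mathcal T$. By Lemma~\ref{Small}, the tangent space of the orbit of $\partial$ contains $(\operatorname{ad}\partial)^2(\mathfrak d)=\operatorname{ad}\partial(\mathfrak d)$. Hence that orbit is dense in $\mathcal T$. Orbits of unipotent groups on affine varieties are closed \cite[4.10]{Bor}, so $U$ is transitive on $\mathcal T$.

The elements of $U$ taking $\partial'$ to $\partial$ form a variety over $k$, which is a coset of a unipotent group. The number of its components is a power of $p$, hence odd. So some component is defined over an extension of $k$ of odd degree, and it has a rational point by Lang's theorem \cite[16.5]{Bor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Grading}]
Let $H$ be adapted to $N>R$, with $\sigma$, $M$ and $\varphi$ as above. We show that a conjugate of $H$ is adapted to $N_1$. Apply Lemma~\ref{Conj} to $\varphi(M)$. Conjugating $H$ and $\varphi$ by $u$ preserves \eqref{Adapted}, so we may assume $u=1$. Put $\varphi_1=\gamma\varphi$, regard $\psi$ as a map on $M$ and let $M_1=\ker\psi$. Then $\varphi_1$ maps $kM_1$ onto $\ker\partial=kN_1$. By \eqref{Adapted} and \eqref{Gamma},
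\begin{equation}\label{Second}
\pi_{N_1}(m)\equiv\pi_{N_1}(\gamma^{-1}\varphi_1(m))\equiv\varphi_1(m)\bmod J^2\qquad(m\in M_1).
\end{equation}

Let $h\in H$ and write $h_0=vg$ with $g\in G$ and $v\in1+\I(N)$. By \eqref{Mult},
\begin{equation}\label{Equiv}
\varphi({}^hx)\equiv{}^{vg}\varphi(x)\bmod J^2\qquad(x\in kM).
\end{equation}
The linear extension $\chi:kN\to k$ vanishes on $J\cap kN$, is a homomorphism on $1+\I(N)$ and is invariant under $G$. Since $\psi(m)=\chi(\varphi_1(m))=\chi(\varphi(m))$, it follows from \eqref{Equiv} that $M_1$ is normal in $H$. Consequently the automorphism $c:y\mapsto\varphi_1({}^h\varphi_1^{-1}(y))$ of $kN$ preserves $kN_1$. Put $w=\gamma(v)$. For $b\in B$, the element $b'=c(g^{-1}bg)$ lies in $kN_1$, and \eqref{Gamma} and \eqref{Equiv} give
$$wb\equiv b'w\bmod J^2.$$
The same congruence holds for each component $w_j$ of $w$ with respect to the cosets of $N_1$. As in Coleman's argument \cite{Col}, some $w_i$ has non-zero augmentation and is therefore a unit. For $j\ne i$, the element $y=w_i^{-1}w_j$ is supported on $N\setminus N_1$ and commutes with $B$ modulo $J^2$.

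Write $y=\sum_xf_xx$, with $f_x\in kB$ and $x$ running over representatives of the cosets of $B$ in $N\setminus N_1$. Then $f_x([b,x]-1)\in\I(E)^2kB$ for all $b\in B$. By Lemma~\ref{Step} we can choose $b$ with $1\ne[b,x]\in E$. As $kB$ is free over $kE$, this forces $f_x\in\I(E)kB$. Thus $y\in J$, and $h\equiv wg\equiv w_ig\bmod J$.

So every $h\in H$ is congruent modulo $J$ to an element supported on one coset $\sigma_1(h)$ of $N_1$. This coset is the image of $h$ in $k[G/N_1]$, so $\sigma_1:H\to G/N_1$ is an epimorphism. Its kernel is $M_1$, because $m\equiv\varphi_1(m)\bmod J$ for $m\in M$. Together with \eqref{Second}, this shows that $H$ is adapted to $N_1$.
\end{proof}

\section{Extensions of groups of class two}\label{Two}

\emph{In this section $Q$ is a finite $p$-group and $C$ is a finite $\Z_pQ$-module.}

A \emph{Heisenberg extension} is a finite $p$-group $G$ with an epimorphism $G\to Q$, with kernel $N_G$, and an equivariant embedding of $C$ such that $N_G'\le C\le Z_G$, where $Z_G=\ZZ(N_G)$. Isomorphisms are required to induce the identity on $Q$ and $C$. Put $\ov G=G/C$ and $A_G=N_G/C$; the latter is a $Q$-module, written additively. Let $\omega:A_G\times A_G\to C$ be the commutator form and $\alpha_G\in H^2(\ov G,C)$ the class of $G$.

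The \emph{orthogonal sum} of $G_1$ and $G_2$ is
$$G_1\perp G_2=(G_1\times_QG_2)/\{(c,c^{-1}):c\in C\}.$$
Its class is the sum of the inflations of $\alpha_{G_1}$ and $\alpha_{G_2}$. We write $-G$ for $G$ with the embedding of $C$ inverted. A finite $\Z_pQ$-module $K$ with an equivariant alternating $C$-valued form $\omega$ defines the \emph{split} extension $\Sp(K)=(K\times C)\rtimes Q$, where $(a,c)(a',c')=(a+a',c+c'+\frac12\omega(a,a'))$.

The algebra $kG$ is graded by $Q$. Put $J_G=\jj(Z_G)kG$. A \emph{quasi-isomorphism} $\theta:H\rightsquigarrow G$ is an isomorphism of graded algebras $kH/J_H^2\to kG/J_G^2$ which on $kZ_H$ is induced by an isomorphism $\theta_Z:kZ_H\to kZ_G$ fixing $C$ pointwise. It induces an isomorphism $\ell(\theta):k\otimes A_H\to k\otimes A_G$, because $k\otimes A_G=\I(N_G)/(\I(N_G)^2+\I(C)kN_G)$. Quasi-isomorphisms can be composed and inverted. They also have orthogonal sums, since each homogeneous component of $k[G_1\perp G_2]$ is the tensor product over $kC$ of the corresponding components of $kG_1$ and $kG_2$.

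\begin{theorem}\label{ClassTwo}
Assume that $[k:\F_p]$ is odd or that $C=1$. If there is a quasi-isomorphism $H\rightsquigarrow G$, then $H\cong G$.
\end{theorem}

We will treat $\alpha_G$ as a quadratic form. Let $\Gamma$ be any group with a homomorphism to $Q$. A \emph{point} of $\ov G$ is a homomorphism $x:\Gamma\to\ov G$ over $Q$, and a \emph{vector} is a $1$-cocycle $a:\Gamma\to A_G$. The points, if there are any, form an affine space over the $\Z_p$-module of vectors. By composition, a homomorphism $\ov H\to\ov G$ over $Q$ gives an affine map from points to points, and a cocycle $\ov H\to A_G$ gives an affine map from points to vectors. Identities between points and vectors are meant to hold for all $\Gamma$. The first part of the next lemma is a form of a formula of Zarhin \cite{Zar}.

\begin{lemma}\label{Quad}
Let $G$ be a Heisenberg extension and $\alpha=\alpha_G$.
\begin{enumerate}[label=$(\arabic*)$]
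\item There is a unique symmetric biaffine function $\alpha(x,y)\in H^2(\Gamma,C)$ of two points with $\alpha(x,x)=x^*\alpha$. Denote its linear parts by $\alpha(x,a)$ and $\alpha(b,a)$. Then $\alpha(b,a)$ is the class of $(s,t)\mapsto\frac12\omega(b(s),{}^sa(t))$.
\item Let $\pi$ be an idempotent endomorphism of $\ov G$ over $Q$ with $\alpha(\pi x,y)=\alpha(x,\pi y)$, and let $G_0$ be the preimage of $\pi(\ov G)$ in $G$. Then $x\mapsto(\pi x,x-\pi x)$ lifts to an isomorphism $G\cong G_0\perp\Sp(\ker\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lift $x,a,b$ to maps $\tilde x,\tilde a,\tilde b:\Gamma\to G$. Comparing the factor sets of $\tilde a\tilde b\tilde x$, $\tilde a\tilde x$, $\tilde b\tilde x$ and $\tilde x$ shows that
$$(x+a+b)^*\alpha-(x+a)^*\alpha-(x+b)^*\alpha+x^*\alpha$$
is the class of $\omega(b(s),{}^sa(t))$. This is biadditive and independent of $x$. So $x\mapsto x^*\alpha$ is a quadratic function, and it has a unique polarization because $2$ is invertible.

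(2) With $a=x-\pi x$ we have $\alpha(\pi x,a)=\alpha(x,\pi a)=0$. Hence $\alpha(x,x)=\alpha(\pi x,\pi x)+\alpha(a,a)$. For $\Gamma=\ov G$ and $x$ the identity, this says that the two extensions have the same class.
\end{proof}

The next construction passes from algebras to groups. Let $U=\Z_p^n$ carry the form $\GEN{\varepsilon_1,\dots,\varepsilon_n}$, where $\varepsilon_i=\pm1$, and suppose that $U=U_+\oplus U_-$ with $U_+$ and $U_-$ totally isotropic. Put
$$G^U=\varepsilon_1G\perp\dots\perp\varepsilon_nG,\qquad W=(-H^U)\perp G^U,$$
so that $A_W=(U\otimes A_H)\oplus(U\otimes A_G)$. Let $X$ be the preimage in $W$ of $\ov X=(U_+\otimes A_H)\oplus(U_-\otimes A_G)$. It is an abelian normal subgroup of $W$.

\begin{lemma}\label{Key}
Let $\theta:H\rightsquigarrow G$, and define $L:k\otimes A_W\to k\otimes U\otimes A_G$ by $L(b,a)=a-\ell(\theta)b$. There is a $1$-cocycle $u:W\to V(X)$ such that $u(x)=x$ for $x\in X$ and $L(\ell(u(w)))=L(w)$ for $w\in N_W$. In particular, $X$ has a complement in $W$.
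\end{lemma}

\begin{proof}
Write $N$ and $Z$ for $N_{G^U}$ and $Z_{G^U}$, and write $\theta$ also for the induced quasi-isomorphism $H^U\rightsquigarrow G^U$. The group $W$ acts on $\mathcal M=kN/\jj(Z)^2kN$ by $(h,g)\cdot m=g\,m\,\theta(h)^{-1}$. Modulo $\I(C)$ the algebra $\mathcal M$ is commutative, and $w\in N_W$ acts as multiplication by a unit with linear part $L(w)$. Since $U=U_+\oplus U_-$, the map $L$ is bijective on $k\otimes\ov X$. So the units attached to the elements of $X$ generate $\mathcal M/\I(C)\mathcal M$. As $C\le X$, Nakayama's lemma gives $\mathcal M=kX\cdot1$.

Let $X_0\le X$ be the preimage of $(U_+\otimes Z_H/C)\oplus(U_-\otimes Z_G/C)$. It acts through the homomorphism $kX_0\to kZ$ given by $(h,g)\mapsto g\,\theta_Z(h)^{-1}$. This map is onto, by the argument just used. The existence of $\theta$ implies $|Z_H|=|Z_G|$ and $|N_H|=|N_G|$, so $|X_0|=|Z|$ and $|X|=|N|$. Hence $kX_0\to kZ$ is an isomorphism, and it maps $\jj(X_0)$ onto $\jj(Z)$. Comparing dimensions, we find that $\mathcal M$ is free on $1$ over $kX/\jj(X_0)^2kX$.

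Define $u(w)$ in this algebra by $w\cdot1=u(w)\cdot1$. Then $u(ww')=u(w)\,{}^wu(w')$, and the image of $u$ in $V(X)$ is the required cocycle. Compose it with $\rho$ and with a $\Z_p$-linear map $\OO\to\Z_p$ fixing $1$. The result is a cocycle $W\to X$ that is the identity on $X$, and its kernel is a complement to $X$.
\end{proof}

\begin{lemma}\label{Affine}
If $H\rightsquigarrow G$, then $H\cong G_0\perp\Sp(K)$ and $G\cong G_0\perp\Sp(K')$ for some $G_0$, $K$ and $K'$.
\end{lemma}

\begin{proof}
Put $\alpha=\alpha_G$ and $\beta=\alpha_H$. Below, $x,x'$ are points of $\ov H$ and $y$ is a point of $\ov G$, while $a$ and $b$ are vectors with values in $A_G$ and $A_H$ respectively. By Lemma~\ref{Key}, the map $\ov W\to\ov W/\ov X$ has a homomorphic section $s$ with $s^*\alpha_W=0$. We use this for two choices of $U$.

First let $U=\GEN{1,-1}$, with $U_+$ spanned by $(1,-1)$ and $U_-$ by $(1,1)$. Then $\ov W/\ov X=A_G\rtimes\ov H$ and $s$ has the form
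$$(x,a)\mapsto(x+b,\,x-b,\,y+a,\,y-a),\qquad b=\delta_0x+\psi a,\quad y=\phi x+\kappa a.$$
Here $\phi:\ov H\to\ov G$ is a homomorphism over $Q$, $\delta_0$ is a cocycle, and $\psi$ and $\kappa$ are module homomorphisms. The equation $s^*\alpha_W=0$ reads $\alpha(y,a)=\beta(x,b)$. Its odd part in $a$ is the first of the following identities. The second comes in the same way from the inverse quasi-isomorphism, with $\phi':\ov G\to\ov H$ and $\psi':A_H\to A_G$:
\begin{equation}\label{Adj}
\alpha(\phi x,a)=\beta(x,\psi a),\qquad\beta(\phi'y,b)=\alpha(y,\psi'b).
\end{equation}

Next let $U=\GEN{1,1,1,1}$, which is hyperbolic over $\Z_p$. Apply $s$ to the image of the point $(x,x,x,x,\phi x,\phi x,\phi x,\phi x)$. We get a point with coordinates $x+b_i$ and $\phi x+a_i$, where $(b_i)$ and $(a_i)$ are obtained from $x$ through cocycles on $\ov H$ with values in $U_+\otimes A_H$ and $U_-\otimes A_G$. By isotropy $\sum\beta(b_i,b_i)=\sum\alpha(a_i,a_i)=0$, and so
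$$4\beta(x,x)+2\beta\bigl(x,\textstyle\sum b_i\bigr)=4\alpha(\phi x,\phi x)+2\alpha\bigl(\phi x,\textstyle\sum a_i\bigr).$$
By \eqref{Adj} there is therefore a cocycle $\delta:\ov H\to A_H$ with $\alpha(\phi x,\phi x)=\beta(x,x)+2\beta(x,\delta x)$. Polarizing,
\begin{equation}\label{Pol}
\alpha(\phi x,\phi x')=\beta(x,x')+\beta(x,\delta x')+\beta(x',\delta x).
\end{equation}
Define homomorphisms $\phi_0:\ov H\to\ov G$ and $\psi_0:\ov G\to\ov H$ over $Q$ by
$$\phi_0x=\phi x-\psi'\delta x,\qquad\psi_0y=\phi'y+\delta\phi'y+\psi(y-\phi\phi'y).$$
From \eqref{Adj}, and \eqref{Pol} with $x'=\phi'y$, we obtain
$$\alpha(\phi_0x,y)=\alpha(\phi x,\phi\phi'y)+\beta(x,\psi(y-\phi\phi'y))-\beta(\phi'y,\delta x)=\beta(x,\psi_0y).$$

Thus $\tau=\psi_0\phi_0$ is self-adjoint for $\beta$. Choose $m\ge 1$ with $\tau^{2m}=\tau^m$ and $P$ as in \eqref{P}. As $P(1)=1$, the affine combination $P(\tau)$ is an endomorphism of $\ov H$. The maps $\mu=\phi_0P(\tau)$ and $\nu=P(\tau)\psi_0$ satisfy
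$$\alpha(\mu x,y)=\beta(x,\nu y),\qquad\mu\nu\mu=\mu,\qquad\nu\mu\nu=\nu.$$
So $\nu\mu$ and $\mu\nu$ are self-adjoint idempotents, and $\mu$ restricts to an isomorphism between their images under which $\alpha$ pulls back to $\beta$. Now apply Lemma~\ref{Quad}(2).
\end{proof}

It remains to compare $K$ and $K'$, and for this we need to cancel $G_0$. A \emph{corner} from $H$ to $G$ is a pair $(f,f^*)$ of linear maps $f:k\otimes A_H\to k\otimes A_G$ and $f^*:k\otimes A_G\to k\otimes A_H$ that are the corresponding matrix blocks of $\ell(\Theta)$ and $\ell(\Theta)^{-1}$, for some quasi-isomorphism $\Theta:H\perp H_1\rightsquigarrow G\perp G_1$.

\begin{lemma}\label{Cancel}
If $G_0\perp\Sp(K)\rightsquigarrow G_0\perp\Sp(K')$, then there is a corner $(f,f^*)$ from $\Sp(K)$ to $\Sp(K')$ such that $f$ and $f^*$ are mutually inverse.
\end{lemma}

\begin{proof}
Corners can be composed. Indeed, given $\Theta$ as above and $\Theta':G\perp G_2\rightsquigarrow T\perp T_1$, follow $\Theta\perp\mathrm{id}_{G_2}$ by $\Theta'\perp\mathrm{id}_{G_1}$. If $(f,f^*)$ is a corner then so is $(f^*,f)$. The inclusion of an orthogonal summand and the projection onto it form a corner, and the exchange $H\perp G\cong G\perp H$ gives the zero corner.

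Let $(f_i,f_i^*)$ be corners from $H$ to $G$ defined by $\Theta_i$, for $i=1,2,3$. Apply Lemma~\ref{Quad}(2) to $H\perp H\perp-H$ and the idempotent $(x_1,x_2,x_3)\mapsto(x,x,x)$, where $x=x_1+x_2-x_3$. It exhibits $H$ as an orthogonal summand, and we do the same for $G$. With respect to these summands, $\Theta_1\perp\Theta_2\perp\Theta_3$ has the corner $(f_1+f_2-f_3,\,f_1^*+f_2^*-f_3^*)$. So the corners from $H$ to $G$ form an additive group.

Consequently the corners from $G_0\perp\Sp(K)\perp\Sp(K')$ to itself form a finite ring with involution. The three summands give projections $e_0,e,e'$, and $e_0+e\sim e_0+e'$ by hypothesis. Lemma~\ref{Witt}(1) yields $e\sim e'$.
\end{proof}

\begin{lemma}\label{Top}
Let $(f,f^*)$ be a corner from $\Sp(K)$ to $\Sp(K')$, where $p^nK=p^nK'=0$. There are $\OO Q$-homomorphisms $\phi:\OO\otimes K\to\OO\otimes K'$ and $\psi:\OO\otimes K'\to\OO\otimes K$ such that, for $b\in K$ and $a\in K'$,
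$$\omega(\phi b,a)=\omega(b,\psi a),\qquad p^{n-1}\phi b=p^{n-1}F^n(fb),\qquad p^{n-1}\psi a=p^{n-1}F^n(f^*a).$$
\end{lemma}

\begin{proof}
Let $\Theta:\Sp(K)\perp H_1\rightsquigarrow\Sp(K')\perp G_1$ define the corner. Apply Lemma~\ref{Key} to $\Theta$, with $U=\GEN{1,-1}$ and $U_\pm$ spanned by $v_\pm=(1,\mp1)$. The split summand of $W$ contains the abelian subgroups
$$Y=(v_+\otimes K)\oplus(v_-\otimes K'),\qquad Y^\vee=(v_-\otimes K)\oplus(v_+\otimes K').$$
We have $X=Y\times X_1$, where $X_1$ is the part of $X$ that comes from $H_1$ and $G_1$. The subgroup $X_1$ contains $C$, is normal in $W$ and is centralized by $Y^\vee$. Since $N_W$ acts trivially on $X/X_1\cong Y$, the composite
$$\Phi:Y^\vee\xrightarrow{\ u\ }V(X)\longrightarrow V(Y)\xrightarrow{\ \rho\ }\OO\otimes Y$$
is a $Q$-homomorphism. We claim that the commutator form of $W$ satisfies
\begin{equation}\label{Sym}
\omega(y,\Phi y')=\omega(y',\Phi y)\qquad(y,y'\in Y^\vee).
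\end{equation}

Lift $u(y)$ and $u(y')$ to $t,t'\in\OO X$ of augmentation $1$. As $y$ and $y'$ commute, the unit $r=({}^yt'/t')\,({}^{y'}t/t)^{-1}$ has trivial image in $V(X)$. The coefficients of $\log r$ at the elements of $X_1$ vanish, because these elements are fixed by $y$ and $y'$. So Lemma~\ref{Rho}(1) gives $\rho'(r)=0$, where $\rho'=\sum_{x\in X_1}\rho_x$. The map $\rho'$ is $W$-equivariant, whence $\rho'(r)=\omega(y,\rho't')-\omega(y',\rho't)$. Finally, $\rho't$ and $\rho't'$ are congruent to $\Phi y$ and $\Phi y'$ modulo $\OO\otimes X_1$. This proves \eqref{Sym}.

Define $\phi$ and $\psi$ by letting $-v_-\otimes\phi b$ be the $K'$-component of $\Phi(v_-\otimes b)$ and $-v_+\otimes\psi a$ the $K$-component of $\Phi(v_+\otimes a)$. Then \eqref{Sym} becomes $2\omega(b,\psi a)=2\omega(\phi b,a)$. By Lemma~\ref{Key}, the linear parts of $u(v_-\otimes b)$ and $u(v_+\otimes a)$ in $k\otimes\ov X$ are $-v_-\otimes\ell(\Theta)b$ and $-v_+\otimes\ell(\Theta)^{-1}a$. The other two formulas now follow from Lemma~\ref{Rho}(3) applied to $Y$.
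\end{proof}

\begin{proof}[Proof of Theorem~\ref{ClassTwo}]
Choose decompositions as in Lemma~\ref{Affine} with $|G_0|$ maximal, and suppose that $K$ and $K'$ are not both zero. By symmetry we may assume that $\exp(K)=p^n\ge\exp(K')$. Lemmas~\ref{Cancel} and~\ref{Top} give adjoint maps $\phi$ and $\psi$ such that $\psi\phi$ is the identity on $p^{n-1}K\ne0$.

Let $\mathcal R$ be the ring of pairs $(\mu,\nu)$ of $Q$-endomorphisms of the orthogonal sum of $K$ and $K'$ with $\omega(\mu a,b)=\omega(a,\nu b)$. Its product is $(\mu,\nu)(\mu',\nu')=(\mu\mu',\nu'\nu)$ and its involution exchanges the two entries. Let $e,e'\in\mathcal R$ be the projections onto $K$ and $K'$, so that $g=(\phi,\psi)\in e'(\OO\otimes\mathcal R)e$. For a suitable $P$ as in \eqref{P}, the element $gP(g^*g)$ is a partial isometry. It is non-zero because $P(\psi\phi)$ is the identity on $p^{n-1}K$.

If $C=1$, then $\mathcal R$ is a product of two rings exchanged by the involution. So under either hypothesis Lemma~\ref{Witt}(2) gives a non-zero partial isometry $(\mu,\nu)\in e'\mathcal Re$. Then $\mu$ is an isometry between the non-zero orthogonal summands $\nu\mu K$ of $K$ and $\mu\nu K'$ of $K'$. Adding this summand to $G_0$ contradicts the maximality of $|G_0|$.
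\end{proof}

\section{Proofs of the main results}\label{Proofs}

The following lemma connects the two previous sections.

\begin{lemma}\label{Comm}
Let $R$ and $S$ be finite $p$-groups of class at most $2$, let $Z=\ZZ(R)$ and let $\varphi:kS\to kR$ be an isomorphism. There is an isomorphism $\varphi_Z:k\ZZ(S)\to kZ$ that agrees with $\varphi$ modulo $\jj(Z)^2kR$ and maps $S'$ onto $R'$.
\end{lemma}

\begin{proof}
Let $\varphi_Z$ be the isomorphism induced by $\varphi$ on the centers modulo the ideals $\mathcal N$ of Proposition~\ref{Known}(2). A non-central class sum $\hat g$ of $R$ is a multiple of $1+z+\dots+z^{p-1}$ for some $z\in R'$ of order $p$. In $kR$ this factor equals $(z-1)^{p-1}$, so $\mathcal N\subseteq\jj(Z)^2kR\cap\I(R')kR$. In $\OO R$ we get $\hat g^n\in p^{n-1}\OO R$.

For $u\in\OO R$ congruent to $1$ modulo the radical, put $\lambda(u)=\pi_Z(\log u)$. Then $[R:Z]\lambda(u)$ is the logarithm of the determinant of $u$ acting on the free $\OO Z$-module $\OO R$. Hence $\lambda$ is a homomorphism. It takes values in $p\OO Z$ on $1+p\OO R$. It also does so on the elements $1+f\hat g$ with $f$ central: here $\pi_Z(f\hat g)\in p\OO Z$ because $\mathcal N$ is an ideal, and $p^{n-1}/n\in p\Z_p$ for $n\ge2$. The images of these elements generate $1+\mathcal N$.

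Let $x,y\in S$ and $c=\varphi_Z([x,y])$. Then $c\in[\varphi(x),\varphi(y)](1+\mathcal N)$, and $\lambda$ vanishes on commutators. So a lift $\tilde c\in\OO Z$ of $c$ satisfies $\log\tilde c\in p\OO Z$. The lift $\tilde c\exp(-\log\tilde c)$ has logarithm $0$, and therefore finite order. By Proposition~\ref{Known}(3), $c\in Z$. Since $c-1\in\I(R')kR$, we get $c\in R'$. Thus $\varphi_Z(S')\le R'$, and equality holds because $|S'|=|R'|$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{C}]
By Proposition~\ref{Known}(1) we may assume that $k$ is finite. By Theorem~\ref{Grading}, after an extension of odd degree, we may assume that $H$ is a group basis of $kG$ adapted to $R$. Put $Q=G/R$, let $S$ be the kernel of $\sigma:H\to Q$, and let $\varphi:kS\to kR$ be the isomorphism in \eqref{Adapted}. By \eqref{Mult}, the map $h\mapsto h_0$ extends to a homomorphism of $Q$-graded algebras $\theta:kH\to kG/J^2$. It agrees with $\varphi$ on $kS$ and its image contains a unit of each degree, so it is onto.

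Suppose that $R$ has class at most $2$. Then so does $S$, by Proposition~\ref{Known}(2). As $E\le\ZZ(R)$, we have $J\subseteq J_G=\jj(\ZZ(R))kG$. The map $\varphi_Z$ of Lemma~\ref{Comm} takes $\jj(\ZZ(S))$ onto $\jj(\ZZ(R))$. Hence $\theta$ induces a graded epimorphism $kH/J_H^2\to kG/J_G^2$, which is bijective by dimension. Identify $S'$ with $C=R'$ through $\varphi_Z$. This identification is $Q$-equivariant, by \eqref{Equiv} and because $\ZZ(R)$ embeds in $V(\ZZ(R))$. We have obtained a quasi-isomorphism $H\rightsquigarrow G$, and Theorem~\ref{ClassTwo} proves Theorem~\ref{C}(2). Theorem~\ref{A} is the case $A=E$.

For arbitrary $R$, the map $\varphi$ induces an isomorphism $k[S/S']\to k[R/R']$. In the same way $\theta$ then induces a quasi-isomorphism $H/S'\rightsquigarrow G/R'$ of Heisenberg extensions with $C=1$. Theorem~\ref{ClassTwo} now proves Theorem~\ref{C}(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
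(1) Let $E$ be maximal among the abelian normal subgroups of $G$ contained in $G'$. Then $E$ is elementary abelian and $\Cen_{G'}(E)=E$. Hence $\Cen_G(E)'\le E$, and Theorem~\ref{A} applies.

(2) Let $|G|=3^n$. If $n\le4$ then $G'$ has exponent at most $3$. If $n\ge5$, then $\gamma_{n-2}(G)$ is elementary abelian of order $9$ and its centralizer is a maximal subgroup of class at most $2$; see \cite{Bla58} or \cite[III.14]{Hup}.

(3) Let $E$ be a maximal elementary abelian normal subgroup of $G$ and put $N=\Cen_G(E)$. By Alperin's theorem \cite[III.12.1]{Hup}, $\Omega_1(N)=E$.

Suppose that $|E|\le p^2$, so that $[G:N]\le p$. An elementary abelian normal subgroup of order $p^3$ would meet $N$ in a subgroup of $E$ of order at least $p^2$, and hence contain $E$ properly. So there is none. For $|G|\le p^4$ we use \cite{SS}. Otherwise, by \cite[Theorem~4.1]{Bla61}, $G$ is metacyclic, or a $3$-group of maximal class, or has a normal subgroup of exponent $p$ with cyclic quotient. These cases are covered by \cite{San96}, (2) and (1).

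Suppose that $|E|\ge p^3$. By Theorem~\ref{A} we may assume that $N/E$ is not abelian. The elements of order $p$ of $N$ are central, and by \cite{Buc} the same is true in $N/E$. No non-abelian group of order $p^3$ has this property. So $G=N$ and $|G/E|=p^4$, and the only possibility is
$$G/E=\GEN{a,g\mid a^{p^2}=g^{p^2}=1,\ [g,a]=a^p}.$$
Lift $a$ and $g$ to $G$ and let $K=\GEN{a,g}$. Then $G=K\times E_0$ for some $E_0\le E$. The element $w=[g,a]\in a^pE$ commutes with $a$, and $[g,w]=[g,a^p]=w^p$. Thus $K'=\GEN w$. Two-generated groups of order at most $p^{11}$ with cyclic commutator subgroup are determined by their group algebras over $\F_p$ \cite{GR23}, and elementary abelian direct factors can be cancelled \cite[Theorem~4.1]{MSS}. Hence $G$ is determined by $\F_pG$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $A$ be an abelian maximal subgroup of $G$. If $R(A)=A$ we apply Theorem~\ref{C}(1). Otherwise $G'=[A,g]$ is cyclic for some $g\notin A$. Let $z=[a,g]$ generate it and write ${}^gz=z^r$ with $r\equiv1\bmod p$. Then $1=[a,g^p]=z^{1+r+\dots+r^{p-1}}$, and the exponent has $p$-adic valuation $1$. So $|G'|\le p$ and $[G:\ZZ(G)]\le p^2$, and \cite{Dre} applies.

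A Sylow $p$-subgroup of a symmetric group, or of $\mathrm{GL}_n(q)$ with $p\nmid q$, is a direct product of wreath products of a cyclic group by a permutation group. The product $A$ of the base groups satisfies $\Cen_G(\Omega_1(A))=A$. If $p\mid q$, the Sylow subgroup is the unitriangular group, in which the matrices differing from the identity only in the first row form a self-centralizing elementary abelian normal subgroup $A$. In both cases $R(A)=A$, and Theorem~\ref{C}(1) applies.
\end{proof}

\end{document}
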